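\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\re}{Re}

\begin{document}

\baselineskip=15pt

\title[Holomorphic $\GL_2(\C)$-geometry and irreducible $G$-structures]{Holomorphic
$\GL_2(\C)$-geometry and irreducible $G$-structures on Fujiki class $\mathcal C$ manifolds}
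\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the manifolds in Fujiki class $\mathcal C$, of any dimension at least three, that carry a holomorphic $\GL_2(\C)$-geometry or a holomorphic conformal structure. Both classifications follow from a uniformization theorem for irreducible $G$-structures, which we prove using the K\"ahler--Ricci flow.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a complex manifold of dimension $n$. A holomorphic $\GL_2(\C)$-geometry on $X$ consists of a rank two holomorphic vector bundle $E$ and an isomorphism $TX\simeq S^{n-1}(E)$. When $\bigwedge^2E$ is trivial one speaks of an $\SL_2(\C)$-geometry. For $n=3$, a $\GL_2(\C)$-geometry determines a {\it holomorphic conformal structure}, that is, a nondegenerate holomorphic quadratic form on $TX$ with values in a line bundle. These geometries, and conformal structures in any dimension $n\geq 3$, are {\it irreducible $G$-structures}: reductions of the frame bundle to a group $G\subset\GL_n(\C)$ that acts irreducibly on $\C^n$.

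Biswas and Dumitrescu \cite{BD} proved that a compact K\"ahler manifold of even dimension $n\geq4$ with a $\GL_2(\C)$-geometry is covered by a torus. They also treated K\"ahler--Einstein and Fano manifolds, and obtained partial results in Fujiki class $\mathcal C$ (the class of compact manifolds bimeromorphic to K\"ahler ones) assuming the existence of a nef class of positive self-intersection. They conjectured that the torus conclusion persists for K\"ahler manifolds of odd dimension $n\geq 5$, and for $\SL_2(\C)$-geometries throughout class $\mathcal C$.

We remove all these restrictions, and we allow any irreducible group other than the linear and symplectic ones. Our main result, Theorem \ref{main}, is the following. {\it Let $G\subset\GL_n(\C)$ be irreducible, with Lie algebra containing neither $\mathfrak{sl}_n$ nor $\mathfrak{sp}_n$. A manifold in Fujiki class $\mathcal C$ with a holomorphic $G$-structure is
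\begin{itemize}
\item a finite unramified quotient of a compact complex torus, or
\item an irreducible Hermitian symmetric space of compact type, or
\item a quotient of an irreducible bounded symmetric domain,
\end{itemize}
and the $G$-structure is the standard flat one.}

Corollary \ref{gl2} specializes this to $\GL_2(\C)$: {\it in dimension $n\geq3$, the only manifolds in class $\mathcal C$ with a $\GL_2(\C)$-geometry, apart from torus quotients, are the quadric $Q_3$ and quotients of the Lie ball $D_3$.} This contains the theorems of \cite{BD} just recalled and proves the two conjectures. Corollary \ref{conformal} states that {\it for $n\geq3$, a manifold in class $\mathcal C$ with a holomorphic conformal structure is a torus quotient, the quadric $Q_n$, or a quotient of the Lie ball $D_n$.}

Here is what was known. Kobayashi and Ochiai obtained the above list, for structures modeled on Hermitian symmetric spaces, when $X$ is K\"ahler--Einstein \cite{KO1,KO2}; see McKay \cite{Mc} for the corresponding Cartan geometries. Hwang and Mok settled the uniruled projective case \cite{HM}, and Biswas and McKay the case where $X$ is in class $\mathcal C$ and contains a rational curve \cite{BM}. Jahnke and Radloff classified the projective manifolds with a conformal structure in dimension three \cite{JR1}, and in higher dimension under the assumption that the structure is flat \cite{JR2}. In \cite{JR2} they leave open both the flatness of an arbitrary conformal structure and the general classification. A logarithmic version of the problem is studied in \cite{CM}. Finally, if the first prolongation of the Lie algebra of $G$ vanishes, a classical construction gives a holomorphic affine connection, and the K\"ahler case follows from \cite{IKO}. This applies to $\GL_2(\C)$ for $n\geq4$, so that part of Corollary \ref{gl2} needs no new technique.

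The essential open case was therefore that of a structure modeled on a Hermitian symmetric space, on a manifold whose canonical bundle $K_X$ is nef but neither ample nor numerically trivial. Theorem \ref{nef} says that {\it this case does not occur}. To our knowledge this is new even for conformal structures on projective manifolds. The proof assumes neither flatness nor the abundance conjecture. The $G$-structure is encoded in a holomorphic endomorphism $\sigma$ of $TX\otimes TX$, and we show that the curvature of every K\"ahler metric satisfies
$$R=\frac Sn\,\sigma+\dv\Psi(\nabla\sigma),$$
where $S$ is the scalar curvature and $\Psi$ is a fixed holomorphic tensor. From this we deduce that $\sigma$ becomes almost parallel along the K\"ahler--Ricci flow. It follows that a natural Higgs bundle on $X$ is stable, which forces $K_X$ to be ample.

Several ideas are borrowed. The identity above refines the computation of the Atiyah class in \cite{KO1,KO2}. The Higgs bundle, and its use for uniformization, are due to Simpson \cite{Si}. Bounding slopes by means of a degenerating family of K\"ahler metrics goes back to Enoki \cite{En}. Absorbing a curvature term into gradient terms by passing to a high power is a device familiar from Huisken's pinching estimate \cite{Hu}.

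Let us also indicate the role of two recent preprints. The theorem of Ou \cite{Ou} is used only to know that $K_X$ is nef when $X$ is K\"ahler, non-projective and without rational curves. The theorem of Hacon, Li and Xie \cite{HLX} is used only to pass from K\"ahler manifolds to class $\mathcal C$. Theorem \ref{nef}, and Theorem \ref{main} for projective manifolds, depend on neither.

Section \ref{framework} contains the algebraic preliminaries, Section \ref{minimal} the proof of Theorem \ref{nef}, and Section \ref{classification} the classification. Some problems that remain are listed at the end.

\section{Holomorphic irreducible $G$-structures}\label{framework}

Manifolds are connected. We put $V=\C^n$, with $n\geq3$, and write $I$ for the identity of $V$.

\begin{definition}\label{def}
An algebraic subgroup $G\subset\GL(V)$ is {\it admissible} if it contains the scalars, its Lie algebra $\g$ acts irreducibly on $V$, and $\g$ is neither $\mathfrak{gl}(V)$ nor $\mathfrak{csp}(V)=\C I\oplus\mathfrak{sp}(V)$. A holomorphic {\it $G$-structure} on an $n$-dimensional complex manifold $X$ is a holomorphic principal $G$-subbundle $P$ of the frame bundle of $TX$.
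\end{definition}

The condition on scalars costs nothing, since the structure group can always be enlarged. An admissible group is reductive, and the center of $\g$ is $\C I$. {\it In this section and the next, $G$ is admissible and connected.} Every $G$-equivariant linear map between tensor spaces of $V$ induces, through $P$, a holomorphic bundle map on $X$, which we denote by the same letter.

Let $\Alt\colon V^*\otimes\End V\to\bigwedge^2V^*\otimes V$ be given by $\Alt(B)(u,v)=B(u)v-B(v)u$. The {\it first prolongation} $\g^{(1)}$ is the kernel of $\Alt$ on $V^*\otimes\g$. We use the following classical result.

\begin{theorem}[Cartan, Kobayashi--Nagano \cite{KN}]\label{KN}
If $\g^{(1)}\neq0$, there is a graded simple Lie algebra
$$\s=\s_{-1}\oplus\s_0\oplus\s_1=V\oplus\g\oplus\g^{(1)},$$
in which $[h,v]=hv$ for $h\in\g$, $v\in V$, and the elements of $\g^{(1)}$ are the maps $u\mapsto[u,\xi]$ with $\xi\in\s_1$. The pair $(\g,V)$ is the complexified isotropy representation of an irreducible Hermitian symmetric space $M$ of compact type and of rank at least two.
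\end{theorem}

In this case we say that $G$ is of {\it Hermitian type}. The group $G$ acts on $\s$ by automorphisms. The space $M$ is the quotient of the adjoint group of $\s$ by the maximal parabolic subgroup with Lie algebra $\s_0\oplus\s_1$. Its noncompact dual, a bounded symmetric domain, is denoted by $D$. On $M$ and on $D$, extending the holonomy bundle of the invariant K\"ahler metric gives a $G$-structure, called {\it standard}. On a torus, the standard structures are the translation invariant ones. All standard structures are flat, meaning locally isomorphic to the constant structure on $V$.

Let $G$ be of Hermitian type, and let $\beta$ be one half of the Killing form of $\s$. We identify $\s_1$ with $V^*$ by $\xi(u)=\beta(u,\xi)$. Writing $\kappa$ for the Killing form of $\g$ and $\tr$ for the trace on $V$, we have
\begin{equation}\label{beta}
\beta([u,\xi],h)=\xi(hu),\qquad \beta(h,h')=\tr(hh')+\tfrac12\kappa(h,h')
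\end{equation}
for $u\in V$, $\xi\in V^*$ and $h,h'\in\g$. In particular $\beta(h,I)=\tr h$, so that
\begin{equation}\label{trace}
\tr\,[u,\xi]=\xi(u).
\end{equation}
The first formula in \eqref{beta} also shows that $[V,V^*]=\g$. Take bases $(h_a)$ and $(h^a)$ of $\g$ that are dual for $\beta$, and define
$$\sigma=\sum_a h^a\otimes h_a\in\End(V\otimes V),\qquad Q(A)=\sum_a\tr(h^aA)\,h_a\quad(A\in\End V).$$
The tensor $\sigma$ is $G$-invariant, and $Q(I)=I$. The components of $T\in\End(V\otimes V)$ are defined by $T(e_i\otimes e_k)=T_{ik}^{jl}\,e_j\otimes e_l$, with summation over repeated indices. The partial trace $\tr_1T\in\End V$ has components $T^{il}_{ik}$. Then
\begin{equation}\label{sigma}
[e_i,\xi]e_k=\xi_p\,\sigma_{ik}^{pl}\,e_l,\qquad \tr_1\big((A\otimes I)\sigma\big)=Q(A).
\end{equation}

\begin{lemma}\label{algebra}
Let $G$ be of Hermitian type.
\begin{enumerate}
\item[(i)] Every $h\in\End V$ that annihilates $\sigma$ lies in $\g$.
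\item[(ii)] There is a $G$-equivariant linear map $J\colon\End V\to\End V$ such that $J(A-Q(A))=A-\frac{\tr A}{n}I$ for all $A$.
\item[(iii)] Let $W=W_{-1}\oplus W_0\oplus W_1$ be a graded subspace of $\s$ with $[V,W]\subset W$ and $0\neq W\neq\s$. Then $\dim W_{-1}>\dim W_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The partial contractions of $\sigma$ span $\g$, so $h$ normalizes $\g$. Derivations of the semisimple algebra $[\g,\g]$ are inner, hence $h-h'$ commutes with $[\g,\g]$ for some $h'\in\g$. By Schur's lemma $h-h'$ is a scalar.

(ii) Write $\End V=\C I\oplus\bigoplus_j\g_j\oplus\g^\perp$, where the $\g_j$ are the simple ideals of $\g$ and $\g^\perp$ is the orthogonal complement of $\g$ for the trace form. The map $Q$ vanishes on $\g^\perp$. On $\g_j$ the trace form equals $c_j\kappa$ with $c_j>0$. Since $\beta(Q(A),h)=\tr(Ah)$ for $h\in\g$, formula \eqref{beta} shows that $Q$ acts on $\g_j$ as the scalar $c_j/(c_j+\frac12)<1$. Thus $1-Q$ kills $I$ and is invertible on $\mathfrak{sl}(V)$. Take for $J$ its inverse on $\mathfrak{sl}(V)$, extended by $J(I)=0$.

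(iii) We first show that for $0\neq\xi\in V^*$ the vectors $[u,\xi]v$, with $u,v\in V$, span $V$. Otherwise the set of pairs of lines $(\C\xi,\C\eta)$ in $V^*$ such that $\eta([u,\xi]v)=0$ for all $u,v$ is nonempty. It is a $G$-invariant projective variety, so it contains a point fixed by a Borel subgroup. As $V^*$ is irreducible, we may then take $\xi=\eta$ to be a highest weight vector. A Cartan subalgebra of $\g$ is one of $\s$, so $\xi$ is a root vector of $\s$. If $u\in V$ is a root vector for the opposite root, then $\xi(u)\neq0$ and $[u,\xi]u$ is a nonzero multiple of $u$. This is a contradiction.

If $W_1\neq0$, it follows that $W_{-1}=V$. Moreover $W_1\neq V^*$, since otherwise $W_0\supset[V,V^*]=\g$ and $W=\s$. If $W_1=0$, then $W_{-1}\neq0$, because $\g$ acts faithfully on $V$ and $W\neq 0$.
\end{proof}

We end this section by recalling the usual normalization of torsion; here $G$ need not be of Hermitian type. Fix a $G$-invariant complement $\mathcal N$ of $\Alt(V^*\otimes\g)$ in $\bigwedge^2V^*\otimes V$. A smooth connection of type $(1,0)$ on $P$ is called {\it normal} if its torsion takes values in $\mathcal N$. Adding a $\g$-valued $(1,0)$-form $\gamma$ to a connection adds $\Alt(\gamma)$ to the torsion. Therefore holomorphic normal connections exist locally, and two normal connections differ by a section of the bundle associated with $\g^{(1)}$. In particular, {\it if $\g^{(1)}=0$, then $TX$ has a global holomorphic connection.}

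\section{$G$-structures on K\"ahler manifolds with nef canonical bundle}\label{minimal}

Throughout this section $G$ is of Hermitian type, and $X$ is a compact K\"ahler manifold with a holomorphic $G$-structure $P$. Thus $\sigma$ is a holomorphic endomorphism of $TX\otimes TX$.

Let $\omega=\sqrt{-1}\,g_{i\bar m}dz^i\wedge d\bar z^m$ be a K\"ahler metric, and put $e_i=\partial/\partial z^i$. We write $\nabla$ for the $(1,0)$-part of its Levi--Civita connection, $\Gamma_{ik}^l$ for the Christoffel symbols, and $\Delta=g^{i\bar m}\partial_i\partial_{\bar m}$. The curvature is viewed as the endomorphism $R$ of $TX\otimes TX$ with components
$$R_{ik}^{jl}=-g^{j\bar m}\partial_{\bar m}\Gamma_{ik}^l.$$
The K\"ahler symmetries say that $R$ is self-adjoint and that $A=\tr_1R$ is the Ricci endomorphism, $A^j_p=g^{j\bar m}\Ric_{p\bar m}$. We set $S=\tr A$. For a smooth $(1,0)$-form $Z$ with values in a holomorphic vector bundle, we set $\dv Z=g^{a\bar m}\partial_{\bar m}Z_a$. For scalar valued $Z$, Stokes' theorem gives $\int_X(\dv Z)\,\omega^n=0$. We shall use the Bochner formula for a holomorphic tensor $\tau$,
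\begin{equation}\label{bochner}
\Delta|\tau|^2=|\nabla\tau|^2-\langle A\cdot\tau,\tau\rangle,
\end{equation}
where $A$ acts on tensors as a derivation.

The metric singles out a connection on $P$. Locally, let $\Gamma^0$ be the coefficients of a holomorphic normal connection. By Theorem \ref{KN} and \eqref{sigma}, the normal connections are those with coefficients
$$\widehat\Gamma_{ik}^l=(\Gamma^0)_{ik}^l+\xi_p\sigma_{ik}^{pl},$$
where $\xi$ is a smooth $(1,0)$-form. By \eqref{trace}, exactly one of them induces the Chern connection of $\omega$ on $\det TX$, namely the one with $\xi_i=\partial_i\log\det g-(\Gamma^0)_{ik}^k$. By uniqueness it is globally defined; we call it $\widehat\nabla$. The $(1,1)$-part of its curvature is given by
\begin{equation}\label{Fhat}
-\partial_{\bar m}\widehat\Gamma_{ik}^l=\Ric_{p\bar m}\sigma_{ik}^{pl},
\end{equation}
that is, it equals $[e_i,\rho_m]\,dz^i\wedge d\bar z^m$ with $\rho_m=\Ric_{p\bar m}dz^p$.

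\begin{proposition}\label{identity}
There is a holomorphic endomorphism $\Psi$ of the bundle $T^*X\otimes\End(TX\otimes TX)$, independent of the metric, such that every K\"ahler metric satisfies
\begin{equation}\label{key}
R=\frac Sn\,\sigma+\dv Z,\qquad\text{where } Z=\Psi(\nabla\sigma).
\end{equation}
Moreover, if $\nabla\sigma=0$, then the Levi--Civita connection preserves $P$.
\end{proposition}

\begin{proof}
Put $B=\Gamma-\widehat\Gamma$, a $(1,0)$-form with values in $\End TX$. The two connections agree on $\det TX$, the first is torsion free, and the second is normal. So $B$ takes values in the $G$-module
$$U=\{B\in V^*\otimes\End V\ \mid\ \tr B(u)=0\text{ for all }u,\ \ \Alt(B)\in\mathcal N\}.$$
Since $\sigma$ is parallel for $\widehat\nabla$, we have $\nabla_u\sigma=B(u)\cdot\sigma$.

The equivariant map $B\mapsto B(\cdot)\cdot\sigma$ is injective on $U$. Indeed, an element $B$ of its kernel lies in $V^*\otimes\g$ by Lemma \ref{algebra}(i). Then $\Alt(B)\in\mathcal N\cap\Alt(V^*\otimes\g)=0$, so $B=[\,\cdot\,,\xi]$ for some $\xi\in V^*$, and \eqref{trace} gives $\xi=0$. As $G$ is reductive, this map has an equivariant left inverse $\Psi_0$, defined on all of $V^*\otimes\End(V\otimes V)$. Thus
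$$B=\Psi_0(\nabla\sigma),$$
which proves the last assertion.

By \eqref{Fhat},
\begin{equation}\label{RY}
R=(A\otimes I)\sigma+Y,\qquad Y_{ik}^{jl}=-g^{j\bar m}\partial_{\bar m}B_{ik}^l .
\end{equation}
Taking $\tr_1$ and using \eqref{sigma}, we get $A-Q(A)=\tr_1Y$. By Lemma \ref{algebra}(ii), $A=\frac SnI+J(\tr_1Y)$. Substituting in \eqref{RY} gives
$$R=\frac Sn\,\sigma+\Theta(Y),\qquad \Theta(Y)=Y+\big(J(\tr_1Y)\otimes I\big)\sigma,$$
and $\Theta$ is a holomorphic bundle map independent of $\omega$. Let $e_a\otimes B$ be the tensor with components $\delta_a^jB_{ik}^l$, and set $Z_a=-\Theta(e_a\otimes B)$. Since $\Theta$ commutes with $\partial_{\bar m}$, we have $\dv Z=\Theta(Y)$. By construction, $Z$ is the image of $\nabla\sigma$ under a holomorphic bundle map independent of $\omega$.
\end{proof}

For a torsion free coherent sheaf $\mathcal F$ on $X$, put $\deg_\omega\mathcal F=2\pi n\int_Xc_1(\mathcal F)\wedge\omega^{n-1}$. With this normalization $\deg_\omega K_X=-\int_XS\,\omega^n$. The next proposition is the main estimate of the paper.

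\begin{proposition}\label{flow}
Assume that $K_X$ is nef and that $c_1(X)\neq0$ in $H^2(X,\mathbb R)$. For every $\varepsilon>0$ there is a K\"ahler metric $\omega$ on $X$ for which the form $Z$ of \eqref{key} satisfies
$$\int_X|Z|^2\,\omega^n<\varepsilon\,\deg_\omega K_X .$$
\end{proposition}

\begin{proof}
Fix a K\"ahler metric $\omega_0$. Since $K_X$ is nef, the K\"ahler--Ricci flow
$$\partial_t\omega_t=-\Ric(\omega_t)$$
starting at $\omega_0$ exists for all $t\geq0$ \cite{TZ}, and $[\omega_t]=[\omega_0]+2\pi t\,c_1(K_X)$. Norms, adjoints and derivatives below refer to $\omega_t$. Recall that $\partial_t(\omega_t^n)=-S\,\omega_t^n$ and $(\partial_t-\Delta)S=|\Ric|^2\geq S^2/n$ (see \cite{SW}). By the maximum principle,
\begin{equation}\label{scalar}
S\geq-n/t .
\end{equation}

The volume $v(t)=\int_X\omega_t^n$ is a polynomial of degree at most $n$ with nonnegative coefficients, and $v'(t)=\deg_{\omega_t}K_X$. The nonzero nef class $c_1(K_X)$ contains a nonzero closed positive current, so $v'(0)>0$. Hence
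\begin{equation}\label{volume}
v(t)\to\infty,\qquad v(2t)\leq2^nv(t),\qquad v(2t)-v(t)\geq v(t)-v(0).
\end{equation}

For a fixed holomorphic tensor $\tau$ we have $\partial_t|\tau|^2=-\langle A\cdot\tau,\tau\rangle$. Together with \eqref{bochner} this gives
\begin{equation}\label{heat}
(\partial_t-\Delta)|\tau|^2=-|\nabla\tau|^2 .
\end{equation}
So $\sup_X|\tau|$ does not increase. Applying this to $\tau=\Psi$, we find a constant $C_0$, independent of $t$, with
\begin{equation}\label{Zbound}
|Z|\leq C_0|\nabla\sigma| .
\end{equation}

Now put $N=\sigma-\sigma^*$ and $q=|N|^2$. We have $q=2|\sigma|^2-2\re\tr(\sigma^2)$, and $\tr(\sigma^2)$ is a constant. By \eqref{heat},
\begin{equation}\label{qheat}
(\partial_t-\Delta)q=-2|\nabla\sigma|^2 .
\end{equation}
Since $R$ is self-adjoint and $N$ is skew-adjoint, $\re\tr(RN)=0$. For the same reason $\re\tr(\sigma N)=\frac12\tr(N^2)=-q/2$. Therefore \eqref{key} yields
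\begin{equation}\label{Sq}
Sq=2n\,\re\tr\big((\dv Z)N\big).
\end{equation}

Let $p\geq2$ be an integer. Multiply \eqref{Sq} by $q^{p-1}$ and integrate by parts. As $\sigma$ is holomorphic, $|\bar\partial N|=|\bar\partial\sigma^*|=|\nabla\sigma|$. With $C_1=2nC_0$, we obtain from \eqref{Zbound}
\begin{align*}
\Big|\int_XSq^p\,\omega_t^n\Big|
&\leq C_1\int_X\Big(q^{p-1}|\nabla\sigma|^2+(p-1)\,q^{p-\frac32}|\nabla\sigma|\,|\partial q|\Big)\omega_t^n\\
&\leq\Big(C_1+\frac{C_1^2}4\Big)\int_Xq^{p-1}|\nabla\sigma|^2\,\omega_t^n+p(p-1)\int_Xq^{p-2}|\partial q|^2\,\omega_t^n .
\end{align*}
On the other hand, \eqref{qheat} gives
$$\frac d{dt}\int_Xq^p\,\omega_t^n=-\int_X\Big(2p\,q^{p-1}|\nabla\sigma|^2+p(p-1)\,q^{p-2}|\partial q|^2+Sq^p\Big)\omega_t^n .$$
Fix $p\geq 2$ with $2p\geq C_1+C_1^2/4$. Then $\int_Xq^p\,\omega_t^n$ does not increase. By H\"older's inequality, there is a constant $C_2$ such that
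$$a(t):=\int_Xq\,\omega_t^n\leq C_2\,v(t)^{1-1/p}\qquad\text{for all }t\geq 0.$$

Put $e(t)=\int_X|\nabla\sigma|^2\,\omega_t^n$. From \eqref{qheat} and \eqref{scalar},
$$a'(t)=-2e(t)-\int_XSq\,\omega_t^n\leq-2e(t)+\frac nt\,a(t).$$
Integrating over $[T,2T]$ and using \eqref{volume}, we get
$$2\int_T^{2T}e(t)\,dt\leq a(T)+n\int_T^{2T}\frac{a(t)}t\,dt\leq C_3\,v(T)^{1-1/p},$$
with $C_3$ independent of $T>0$. Since $\int_T^{2T}v'(t)\,dt\geq v(T)-v(0)$, it follows that
$$\min_{T\leq t\leq2T}\ \frac{e(t)}{\deg_{\omega_t}K_X}\leq\frac{C_3\,v(T)^{1-1/p}}{2\,(v(T)-v(0))}.$$
The right-hand side tends to $0$ as $T\to\infty$. In view of \eqref{Zbound}, this proves the proposition.
\end{proof}

We shall need two results from \cite{Si}. The first is the Chern--Weil formula (\cite[Lemma 3.2]{Si}, see also \cite{UY}). Let $\mathcal F$ be a saturated coherent subsheaf of a Hermitian holomorphic vector bundle with curvature $F$. The orthogonal projection $\pi$ onto $\mathcal F$ is in the Sobolev space $W^{1,2}$, and
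\begin{equation}\label{CW}
\deg_\omega\mathcal F=\int_X\big(\tr(\pi\,g^{i\bar m}F_{i\bar m})-|\bar\partial\pi|^2\big)\,\omega^n .
\end{equation}
The second is \cite[Theorem 1 and Proposition 3.4]{Si}. Let $(\mathcal E,\theta)$ be a Higgs bundle on $(X,\omega)$ with $c_1(\mathcal E)=0$ and $\int_X\mathrm{ch}_2(\mathcal E)\wedge\omega^{n-2}=0$. Suppose that it is stable, meaning that every $\theta$-invariant coherent subsheaf of rank strictly between $0$ and $\operatorname{rank}\mathcal E$ has negative degree. Then $\mathcal E$ has a Hermitian metric whose curvature satisfies $F+[\theta,\theta^*]=0$, that is,
\begin{equation}\label{hitchin}
F_{u\bar u}=\theta_u^*\theta_u-\theta_u\theta_u^*\qquad\text{for all }u\in TX .
\end{equation}

\begin{theorem}\label{nef}
Let $G$ be a connected admissible group of Hermitian type, and let $X$ be a compact K\"ahler manifold with a holomorphic $G$-structure. Assume that $K_X$ is nef. Then either $c_1(X)=0$ and $X$ has a finite unramified covering by a torus, or $K_X$ is ample and the universal cover of $X$ is $D$. In both cases the $G$-structure lifts to a standard one.
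\end{theorem}

\begin{proof}
Assume first that $c_1(X)\neq0$. We shall prove that $K_X$ is ample. Consider the bundle associated with $P$ and the $G$-module $\s$,
$$\mathcal E=\mathcal E_{-1}\oplus\mathcal E_0\oplus\mathcal E_1=TX\oplus\ad(P)\oplus T^*X,$$
and put $\theta_u=[u,\,\cdot\,]$ for $u\in TX$. Since $[V,V]=0$, this is a Higgs field. The bundle $\ad(P)$ is self-dual, so $c_1(\mathcal E)=0$.

Let $\omega$ be any K\"ahler metric. The curvature $\widehat F$ of the connection induced on $\mathcal E$ by $\widehat\nabla$ has no $(0,2)$-part. By \eqref{Fhat}, the $(2,2)$-part of $\tr(\widehat F\wedge\widehat F)$ is therefore
$$2\,\beta([e_i,\rho_j],[e_k,\rho_l])\ dz^i\wedge d\bar z^j\wedge dz^k\wedge d\bar z^l .$$
By \eqref{beta} the coefficient equals $2\rho_l([e_i,\rho_j]e_k)$, which is symmetric in $i$ and $k$. So this form is zero, and $\int_X\mathrm{ch}_2(\mathcal E)\wedge\omega^{n-2}=0$.

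Next we bound the degrees of subsheaves. Put $d=\deg_\omega K_X$. Taking $\tr_1$ in \eqref{key} gives $A=\frac SnI+\dv Z'$, with $Z'=\tr_1Z$. For $j=-1,0,1$, let $\mathcal T_j$ be $TX$, $\End TX$, $T^*X$ respectively, so that $\mathcal E_j\subset\mathcal T_j$. Let $\lambda_j$ denote the natural action of the Lie algebra bundle $\End TX$ on $\mathcal T_j$. For the metric induced by $\omega$, the contracted curvature $g^{i\bar m}F_{i\bar m}$ of $\mathcal T_j$ is
$$\lambda_j(A)=-j\,\frac Sn\,\mathrm{Id}+\dv\lambda_j(Z').$$
If $\mathcal F\subset\mathcal T_j$ is saturated of rank $r$, then \eqref{CW} and an integration by parts give
\begin{equation}\label{slope}
\deg_\omega\mathcal F\leq\frac{jr}n\,d+\int_X\big(|\lambda_j(Z')|\,|\bar\partial\pi|-|\bar\partial\pi|^2\big)\omega^n\leq\frac{jr}n\,d+b_n\int_X|Z|^2\omega^n,
\end{equation}
where $b_n>0$ depends only on $n$. Saturation does not lower the degree, so the resulting bound holds for all coherent subsheaves of $\mathcal T_j$.

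Now choose $\omega$ by Proposition \ref{flow}, with $\varepsilon=1/(3nb_n)$. Let $\mathcal W\subset\mathcal E$ be a $\theta$-invariant coherent subsheaf with $0<\operatorname{rank}\mathcal W<\operatorname{rank}\mathcal E$. The filtration $\mathcal E_{-1}\subset\mathcal E_{-1}\oplus\mathcal E_0\subset\mathcal E$ induces a filtration of $\mathcal W$. Its graded pieces are subsheaves $\mathcal W_j\subset\mathcal E_j$, of rank $r_j$ say, and $\theta_u\mathcal W_j\subset\mathcal W_{j-1}$. Lemma \ref{algebra}(iii), applied at a general point of $X$, shows that $r_{-1}>r_1$. By \eqref{slope},
$$\deg_\omega\mathcal W=\sum_j\deg_\omega\mathcal W_j\leq\frac{r_1-r_{-1}}n\,d+3b_n\int_X|Z|^2\omega^n<-\frac dn+\frac dn=0 .$$
So $(\mathcal E,\theta)$ is stable, and $\mathcal E$ has a Hermitian metric satisfying \eqref{hitchin}.

Restrict this metric to $\mathcal E_{-1}=TX$, on which $\theta$ vanishes. Curvature decreases in holomorphic subbundles, so the curvature $F'$ of the restricted metric satisfies
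$$\langle F'_{u\bar u}x,x\rangle\leq-|\theta_u^*x|^2\qquad(u,x\in TX).$$
The identity $I$ is a section of $\mathcal E_0$, and $\theta_uI=-u$. Hence $\langle\theta_u^*u,I\rangle=-|u|^2$, so $\theta_u^*u\neq0$ for $u\neq0$. Consequently $\tr F'_{u\bar u}<0$ for all $u\neq0$. Thus $K_X$ has a metric of positive curvature, and it is ample.

We have shown that either $c_1(X)=0$ or $K_X$ is ample. From here on the result is that of Kobayashi and Ochiai \cite{KO1}; the argument is short, so we include it. By the theorems of Aubin and Yau \cite{Au,Ya}, there is a K\"ahler metric with $A=\mu I$, where $\mu=0$ in the first case and $\mu=-1$ in the second. Then $A\cdot\sigma=0$, and integrating \eqref{bochner} gives $\nabla\sigma=0$. By Proposition \ref{identity}, the Levi--Civita connection preserves $P$, and $R=\mu\sigma$.

If $\mu=0$, the metric is flat. By Bieberbach's theorem $X$ is finitely covered by a torus, on which $P$ is parallel and hence translation invariant. If $\mu=-1$, the curvature is parallel, so the universal cover of $X$ is a Hermitian symmetric space of noncompact type. Its complexified isotropy algebra is spanned by the curvature endomorphisms, and so equals $[V,V^*]=\g$. This space is therefore $D$. Being parallel, $P$ is the standard structure.
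\end{proof}

\section{$G$-structures on K\"ahler and Fujiki class $\mathcal C$ manifolds}\label{classification}

To deduce the classification from Theorem \ref{nef} we use four known results.

\begin{enumerate}
\item[(a)] A $G$-structure of Hermitian type, with $G$ connected, is induced by a canonical holomorphic Cartan geometry modeled on $M$ (\cite{Oc}, \cite[Section 4.1]{CS}). A manifold $X$ in class $\mathcal C$ with a holomorphic Cartan geometry modeled on $L/H$ is a fiber bundle over a manifold without rational curves, the fibers being copies of $H'/H$, with its model geometry, for some subgroup $H\subset H'\subset L$ \cite[Theorem 2]{BM}. In our case the Lie algebra of $H$ is a maximal subalgebra of that of $L$. So if $X$ contains a rational curve, then $X$ is $M$ with its standard structure.

\item[(b)] A manifold in class $\mathcal C$ without rational curves is K\"ahler. This is the smooth case of \cite[Corollary 1.4]{HLX}.

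\item[(c)] A compact K\"ahler manifold without rational curves has nef canonical bundle. For projective manifolds this is Mori's theorem. In general, $K_X$ is pseudoeffective by \cite[Theorem 1.1]{Ou}, and then nef by \cite[Theorem 1.3]{CH}, whose inductive hypothesis is also supplied by \cite{Ou}.

\item[(d)] A compact K\"ahler manifold whose tangent bundle has a holomorphic connection admits a finite unramified covering by a torus \cite{IKO}.
\end{enumerate}

From now on $G$ may be disconnected. We say that it is of Hermitian type if its identity component $G^0$ is. A $G$-structure is standard if it is the extension of a standard $G^0$-structure.

\begin{theorem}\label{main}
Let $G\subset\GL(V)$ be an admissible group, and let $X$ be a compact complex manifold in Fujiki class $\mathcal C$ with a holomorphic $G$-structure. Then one of the following holds:
\begin{enumerate}
\item $X$ has a finite unramified covering by a compact complex torus;
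\item $G$ is of Hermitian type and $X$ is biholomorphic to $M$;
\item $G$ is of Hermitian type and the universal cover of $X$ is $D$.
\end{enumerate}
The induced structure on the torus, on $M$ or on $D$ is standard. In particular, the $G$-structure is flat.
\end{theorem}

\begin{proof}
Suppose first that $G$ is connected and $\g^{(1)}=0$. By Section \ref{framework}, $TX$ has a holomorphic connection. For any holomorphic map $f\colon\C\mathbb P^1\to X$, the bundle $f^*TX$ is then flat, hence trivial, so $df\colon\mathcal O(2)\to f^*TX$ vanishes. Thus $X$ has no rational curves. By (b) it is K\"ahler, and by (d) it is finitely covered by a torus. A $G$-structure on a torus is a holomorphic map from the torus to $\GL(V)/G$. This variety is affine because $G$ is reductive, so the map is constant.

Suppose next that $G$ is connected and of Hermitian type. If $X$ contains a rational curve, we are in case (2) by (a). Otherwise $X$ is K\"ahler by (b) and $K_X$ is nef by (c), and Theorem \ref{nef} gives case (1) or case (3).

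In general, a connected component $X'$ of $P/G^0$ is a finite unramified cover of $X$. It lies in class $\mathcal C$ and carries a $G^0$-structure, so the theorem holds for $X'$. Cases (1) and (3) for $X'$ imply the same for $X$. If $X'=M$, the degree of the covering divides $\chi(M,\mathcal O_M)=1$, so $X=M$.
\end{proof}

The conformal group $\mathrm{CO}(n,\C)$ is admissible for $n\geq3$. It is of Hermitian type, with $M$ the smooth quadric $Q_n\subset\C\mathbb P^{n+1}$ and $D$ the Lie ball $D_n$. Theorem \ref{main} therefore has the following consequence.

\begin{corollary}\label{conformal}
Let $X$ be a manifold in Fujiki class $\mathcal C$, of dimension $n\geq3$, with a holomorphic conformal structure. Then $X$ is finitely covered by a torus, or is the quadric $Q_n$, or is covered by $D_n$. The conformal structure is the standard flat one.
\end{corollary}

\begin{corollary}\label{gl2}
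Let $X$ be a manifold in Fujiki class $\mathcal C$, of dimension $n\geq3$, with a holomorphic $\GL_2(\C)$-geometry. Then $X$ has a finite unramified covering by a torus, unless $n=3$ and $X$ is $Q_3$ or is covered by $D_3$, with the standard conformal structure. If the geometry is an $\SL_2(\C)$-geometry, these exceptions do not occur.
\end{corollary}

\begin{proof}
The geometry defines a $G$-structure, where $G$ is the image of $\GL_2(\C)$ in $\GL(S^{n-1}\C^2)$. This group is irreducible, contains the scalars, and has dimension four, so it is admissible. If it is of Hermitian type, then $\s$ is a simple Lie algebra of rank two and of dimension $2n+4\geq10$. The algebra $G_2$ has no nontrivial grading of the form $\s_{-1}\oplus\s_0\oplus\s_1$, since its highest root has coefficients $3$ and $2$. So $\s=\mathfrak{so}(5,\C)$, $n=3$ and $M=Q_3$. The first assertion now follows from Theorem \ref{main}. For an $\SL_2(\C)$-geometry, $\det TX=(\bigwedge^2E)^{\otimes n(n-1)/2}$ is trivial, which excludes $Q_3$ and the quotients of $D_3$.
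\end{proof}

None of the hypotheses of Theorem \ref{main} can be dropped. Every manifold has a $\GL(V)$-structure, and the simply connected hyper-K\"ahler manifolds have symplectic structures. The product of an elliptic curve and a curve of genus two has a conformal structure; here $\mathfrak{co}(2)$ is reducible. Outside class $\mathcal C$, a non-K\"ahler parallelizable manifold, such as a compact quotient of $\SL_2(\C)$ by a lattice, has a $G$-structure for every $G$.

\section{Related open questions}

\textbf{$\SL_2(\C)$-geometries outside class $\mathcal C$.}

A further conjecture of \cite{BD} predicts that $\SL_2(\C)$-geometries on compact complex manifolds of odd dimension are locally homogeneous. Corollary \ref{gl2} and the flatness statement of Theorem \ref{main} confirm it in class $\mathcal C$. Our method relies on K\"ahler metrics and says nothing beyond that class.

\textbf{Holomorphic projective connections.}

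The rank one model $\C\mathbb P^n$ corresponds to $\g=\mathfrak{gl}(V)$. The tensor $\sigma$ is then parallel for every metric, so Proposition \ref{identity} has no direct analogue. Can the K\"ahler--Ricci flow nevertheless be used to classify compact K\"ahler manifolds with a holomorphic projective connection?

\textbf{Singular and logarithmic versions.}

It would be interesting to extend Theorem \ref{nef} to K\"ahler spaces with klt singularities that have a $G$-structure on their smooth locus, and to the logarithmic conformal structures of \cite{CM}.

\begin{thebibliography}{HLX}

\bibitem[Au]{Au} T. Aubin, \'Equations du type Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes, {\it Bull. Sci. Math.} {\bf 102} (1978), 63--95.

\bibitem[BD]{BD} I. Biswas and S. Dumitrescu, Holomorphic $\GL_2(\C)$-geometry on compact complex manifolds, arXiv:2004.02682.

\bibitem[BM]{BM} I. Biswas and B. McKay, Holomorphic Cartan geometries and rational curves, {\it Complex Manifolds} {\bf 3} (2016), 145--168; arXiv:1005.1472.

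\bibitem[CH]{CH} J. Cao and A. H\"oring, Rational curves on compact K\"ahler manifolds, {\it J. Differential Geom.} {\bf 114} (2020), 1--39.

\bibitem[CS]{CS} A. \v Cap and J. Slov\'ak, {\it Parabolic geometries I}, Math. Surveys Monogr. 154, Amer. Math. Soc., 2009.

\bibitem[CM]{CM} M. Corr\^ea and A. Massarenti, Log-conformal projective manifolds, arXiv:2604.16215.

\bibitem[En]{En} I. Enoki, Stability and negativity for tangent sheaves of minimal K\"ahler spaces, in {\it Geometry and analysis on manifolds}, Lecture Notes in Math. 1339, Springer, 1988, 118--126.

\bibitem[HLX]{HLX} C. Hacon, Y. Li and L. Xie, Fujiki class $\mathcal C$ varieties and a K\"ahler criterion, arXiv:2608.20588.

\bibitem[Hu]{Hu} G. Huisken, Flow by mean curvature of convex surfaces into spheres, {\it J. Differential Geom.} {\bf 20} (1984), 237--266.

\bibitem[HM]{HM} J.-M. Hwang and N. Mok, Uniruled projective manifolds with irreducible reductive $G$-structures, {\it J. Reine Angew. Math.} {\bf 490} (1997), 55--64.

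\bibitem[IKO]{IKO} M. Inoue, S. Kobayashi and T. Ochiai, Holomorphic affine connections on compact complex surfaces, {\it J. Fac. Sci. Univ. Tokyo} {\bf 27} (1980), 247--264.

\bibitem[JR1]{JR1} P. Jahnke and I. Radloff, Projective threefolds with holomorphic conformal structure, {\it Internat. J. Math.} {\bf 16} (2005), 595--607.

\bibitem[JR2]{JR2} P. Jahnke and I. Radloff, Projective manifolds modeled after hyperquadrics, arXiv:1502.07843.

\bibitem[KN]{KN} S. Kobayashi and T. Nagano, On filtered Lie algebras and geometric structures I--IV, {\it J. Math. Mech.} {\bf 13}--{\bf 15} (1964--1966).

\bibitem[KO1]{KO1} S. Kobayashi and T. Ochiai, Holomorphic structures modeled after compact Hermitian symmetric spaces, in {\it Manifolds and Lie groups}, Progr. Math. 14, Birkh\"auser, 1981, 207--222.

\bibitem[KO2]{KO2} S. Kobayashi and T. Ochiai, Holomorphic structures modeled after hyperquadrics, {\it T\^ohoku Math. J.} {\bf 34} (1982), 587--629.

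\bibitem[Mc]{Mc} B. McKay, Holomorphic geometric structures on K\"ahler--Einstein manifolds, arXiv:1308.1613.

\bibitem[Oc]{Oc} T. Ochiai, Geometry associated with semisimple flat homogeneous spaces, {\it Trans. Amer. Math. Soc.} {\bf 152} (1970), 159--193.

\bibitem[Ou]{Ou} W. Ou, A characterization of uniruled compact K\"ahler manifolds, arXiv:2501.18088.

\bibitem[Si]{Si} C. T. Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization, {\it J. Amer. Math. Soc.} {\bf 1} (1988), 867--918.

\bibitem[SW]{SW} J. Song and B. Weinkove, An introduction to the K\"ahler--Ricci flow, in Lecture Notes in Math. 2086, Springer, 2013, 89--188.

\bibitem[TZ]{TZ} G. Tian and Z. Zhang, On the K\"ahler--Ricci flow on projective manifolds of general type, {\it Chinese Ann. Math. Ser. B} {\bf 27} (2006), 179--192.

\bibitem[UY]{UY} K. Uhlenbeck and S.-T. Yau, On the existence of Hermitian--Yang--Mills connections in stable vector bundles, {\it Comm. Pure Appl. Math.} {\bf 39} (1986), S257--S293.

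\bibitem[Ya]{Ya} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I, {\it Comm. Pure Appl. Math.} {\bf 31} (1978), 339--411.

\end{thebibliography}

\end{document}
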